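\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Mob}{\mathrm{M\ddot{o}b}}
\newcommand{\g}{\mathrm{g}}
\newcommand{\cqfd}{\hspace*{\fill}\rule{3mm}{3mm}\medskip}

\begin{document}

\title{Conformal Schwarzian derivatives and smooth rigidity of quasiconformal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a group of $C^\infty$ diffeomorphisms of $S^n$ on which the principal symbol of the conformal Schwarzian derivative is bounded, that is, a uniformly quasiconformal group. We prove that if $G$ is discrete, non-elementary, finitely generated and one-ended, then it preserves a smooth sphere containing its limit set, and its action on this sphere is smoothly conjugate to a M\"obius action. In particular, $G$ is smoothly conjugate to a Kleinian group unless its limit set lies in a proper submanifold. No cocompactness or geometric finiteness is assumed, and the limit set may have measure zero. We deduce that every finitely generated, torsion-free, discrete, uniformly quasiconformal group of diffeomorphisms is isomorphic to a Kleinian group.
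\end{abstract}

\section{Introduction}
On the circle, the failure of a diffeomorphism $f$ to be a M\"obius transformation is measured by the quadratic differential
\begin{equation}
\label{clas}
S(f)=\Big(\big(f''/f'\big)'-\tfrac12\big(f''/f'\big)^2\Big)\,dx^2 .
\end{equation}
Two facts tie the Schwarzian derivative (\ref{clas}) to group actions:

(i) It satisfies $S(f\circ h)=h^*S(f)+S(h)$, and a group preserves a projective structure exactly when this cocycle is a coboundary on it.

(ii) This can happen for purely dynamical reasons. By a theorem of Ghys \cite{ghys}, a smooth action of a closed surface group that is topologically conjugate to a Fuchsian action is smoothly conjugate to one.

Bouarroudj \cite{b} constructed conformal analogues of (\ref{clas}). On $S^n$ they are cocycles with values in differential operators, and they vanish on the M\"obius group $\Mob(S^n)$. We ask when a group on which the principal symbol of these cocycles is \emph{bounded} can be conjugated into their \emph{kernel}.

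Boundedness of the symbol means that the group is uniformly quasiconformal. Our question is therefore the smooth version of a problem of Gehring and Palka \cite{gp}, who asked whether every uniformly quasiconformal group of homeomorphisms of $S^n$ is quasiconformally conjugate to a M\"obius group. The answer is yes for $n=2$ (Sullivan \cite{su}, Tukia \cite{t80}). It is no for $n\geq3$ (Tukia \cite{t81}, Martin \cite{m86}), and Freedman and Skora \cite{fs} found a discrete, virtually free counterexample consisting of $C^\infty$ diffeomorphisms. In higher dimensions, the closest positive results concern two opposite situations:

(i) \emph{The group is large.} Tukia \cite{t86} obtained a quasiconformal conjugacy when the conical limit set has positive measure. In the cocompact setting, smooth rigidity is known from the work of Kanai \cite{ka}, Yue \cite{yue} and Sadovskaya \cite{sa} on quasiconformal Anosov flows.

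(ii) \emph{The group is close to abelian.} Martin \cite{m89} obtained a quasiconformal conjugacy for discrete groups of diffeomorphisms having, for instance, an infinite cyclic central subgroup.

We treat the groups in between, whose limit set is typically a fractal of measure zero and whose dynamics need not be hyperbolic. The main result, Theorem \ref{main}, replaces cocompactness by an algebraic condition. \emph{A finitely generated, one-ended, non-elementary, discrete, uniformly quasiconformal group of diffeomorphisms is smoothly conjugate to a M\"obius group on a smooth invariant sphere that contains its limit set.} The conclusion also holds, with no algebraic or discreteness assumption, for non-elementary groups whose limit set is all of $S^n$, and there is a real-analytic version. Theorem \ref{iso} draws the algebraic consequences. Every finitely generated torsion-free discrete uniformly quasiconformal subgroup of $\Diff(S^n)$ is isomorphic to a Kleinian group, and no infinite discrete one has property (T).

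The proof has two steps. We first show that, in a coordinate linearizing one loxodromic element, the symbol of the Schwarzian derivative vanishes along the limit set, and does so to infinite order in the directions spanned by that set. We then add up the remaining errors along paths in the Cayley graph that stay far from the identity. Such paths exist because the group has one end. The use of linearization and of invariant conformal structures goes back to \cite{t86,ghys,ka,sa}.

\section{Schwarzian derivatives and quasiconformal groups}
Throughout, $n\geq2$, diffeomorphisms and submanifolds are of class $C^\infty$, and maps may reverse orientation. A Kleinian group is a discrete subgroup of some $\Mob(S^k)$. For a vector space $E$ we write $\widehat E=E\cup\{\infty\}$.

\subsection{The symbol of the conformal Schwarzian derivative}
Let $\g$ be the round metric. The first cocycle of \cite{b}, denoted by ${\cal A}(f)$, is a first-order operator from weighted symmetric contravariant $2$-tensors to weighted vector fields. We only need its principal symbol
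$$
\sigma(f)=f^*(\g^{-1}\otimes\g)-\g^{-1}\otimes\g ,
$$
where $f^*$ is the pull-back. It vanishes exactly where $f$ is conformal.

For an injective linear map $A$ between Euclidean spaces, let $H(A)$ be the ratio of its largest to its smallest singular value. If $s_i$ are the singular values of $Df$, the norm of $f^*(\g^{-1}\otimes\g)$ is $(\sum s_i^4)^{1/2}(\sum s_i^{-4})^{1/2}$. This lies between $H(Df)^2$ and $nH(Df)^2$. Hence $\sigma$ is bounded on a group $G\subset\Diff(S^n)$ if and only if
$$
\sup\,\{H(Df(x)):\ f\in G,\ x\in S^n\}<\infty .
$$
Such a group will simply be called \emph{quasiconformal}. No uniform bound on higher derivatives is assumed.

\subsection{Limit sets}
Put $[a,b,c,e]=\dfrac{|a-c|\,|b-e|}{|a-e|\,|b-c|}$. We use two standard properties of $K$-quasiconformal homeomorphisms of $S^n=\widehat{\bbR}^n$ (see \cite{va,tv} and \cite{gm}).

\smallskip
(Q1) There are $C_*\geq1$ and $\alpha\in(0,1]$, depending only on $n$ and $K$, such that
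$$
[fa,fb,fc,fe]\leq\eta([a,b,c,e]),\qquad \eta(t)=C_*\max(t^\alpha,t^{1/\alpha}).
$$

(Q2) Every sequence has a subsequence $(f_k)$ that either converges uniformly to a quasiconformal homeomorphism or \emph{collapses}. The latter means that, for some points $a,b$, we have $f_k\to a$ locally uniformly off $b$, and $f_k^{-1}\to b$ locally uniformly off $a$.

\smallskip
The \emph{limit set} $\Lambda$ of $G$ is the set of points $a$ arising from collapsing sequences in $G$. It is closed and invariant. We put $\Omega=S^n\setminus\Lambda$. The group is \emph{non-elementary} if $\Lambda\neq\emptyset$ and every orbit has at least three points. It is \emph{discrete} if no sequence of distinct elements converges uniformly to a homeomorphism.

A discrete group acts properly discontinuously on $\Omega$. It is finite if $\Lambda$ is empty, virtually cyclic if $\Lambda$ has two points, and non-elementary if $\Lambda$ has more than two points (see \cite{gm,t94}). The next lemma is also standard. We recall the argument because discreteness is not assumed.

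\begin{lem}
\label{lox}
If $G$ is non-elementary, then $\Lambda$ lies in the closure of every orbit. Moreover, $G$ contains a loxodromic element $\gamma$: it has fixed points $p\neq q$ in $\Lambda$, and $\gamma^k\to p$ locally uniformly off $q$.
\end{lem}
{\bf Proof.} Consider a collapsing sequence, with points $a,b$. Every orbit contains a point other than $b$, so its closure contains $a$.

After composing the sequence with an element that moves $a$, if necessary, we have $a\neq b$. Then some $\gamma\in G$ maps a closed ball $D\neq S^n$ into its interior. All positive powers of $\gamma$ map $D$ into $\gamma(D)$, so they stay away from the identity. Hence no subsequence of $(\gamma^k)$ converges to a homeomorphism. By (Q2), the nested sets $\gamma^k(D)$ and $\gamma^{-k}(S^n\setminus D)$ shrink to points $p$ and $q$.
\cqfd

For a non-elementary group, let $m(G)$ be the least dimension of a submanifold of $S^n$, not necessarily closed, that contains a non-empty open subset of $\Lambda$.

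Recall finally that a finitely generated group is \emph{one-ended} if the complement of every finite set in its Cayley graph has exactly one infinite component. This component then contains all but finitely many vertices.

\section{Smooth rigidity}
In this section $G\subset\Diff(S^n)$ is a non-elementary quasiconformal group, and $m=m(G)$.

\subsection{Main theorems}
\begin{thm}
\label{main}
Assume one of the following conditions:

{\rm (a)} $G$ is discrete, finitely generated and one-ended;

{\rm (b)} $\Lambda=S^n$;

{\rm (c)} the elements of $G$ are real-analytic, and $m\geq2$.

\noindent Then:

{\rm (i)} There are a closed $G$-invariant submanifold $\Sigma\supset\Lambda$ and a diffeomorphism $h:\Sigma\to S^m$ such that $h\circ f\circ h^{-1}\in\Mob(S^m)$ for all $f\in G$.

{\rm (ii)} If $\Lambda$ lies in no closed submanifold of positive codimension, then $G$ is conjugate in $\Diff(S^n)$ to a subgroup of $\Mob(S^n)$.
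\end{thm}
Part (ii) follows at once from part (i). In that case, the conformal Schwarzian derivative of the metric $h^*\g$ vanishes on $G$. The hypothesis of (ii) holds, for instance, when $\Lambda$ has Hausdorff dimension greater than $n-1$.

For groups that need be neither discrete nor finitely generated, we obtain rigidity on the limit set.

\begin{thm}
\label{mainp}
Assume that $m\geq3$ and that $\Lambda$ remains connected when any one or two points are removed. Then there are a homomorphism $\rho:G\to\Mob(S^m)$ and a $\rho$-equivariant embedding $\Lambda\to S^m\subset S^n$ which is the restriction of a quasiconformal homeomorphism of $S^n$.
\end{thm}
The rest of this section proves the two theorems. The case $m=1$ of Theorem \ref{main} is completed in the Appendix.

\subsection{Linearization}
Fix $\gamma,p,q$ as in Lemma \ref{lox}.

\begin{lem}
\label{lin}
There is a quasiconformal homeomorphism $N:S^n\to\widehat{\bbR}^n$, with $N(p)=0$ and $N(q)=\infty$, which is a diffeomorphism off $q$ and satisfies
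$$
N\circ\gamma\circ N^{-1}=\lambda O,\qquad 0<\lambda<1,\quad O\in\mathrm O(n).
$$
If $\gamma$ is real-analytic, so is $N$ off $q$.
\end{lem}
{\bf Proof.} Let $A=D\gamma(p)$ and $\lambda=|\det A|^{1/n}$. The group generated by $O=A/\lambda$ is bounded, so $O$ is orthogonal for some inner product.

Let us show that $\lambda<1$. Put $u(y)=|y-p|/|y-q|$, with the chordal distance, and fix $x\neq p,q$. Applying (Q1) to $\gamma^k$ and the points $p,q,\gamma^jx,x$, we get
$$
\frac{u(\gamma^j\gamma^kx)}{u(\gamma^kx)}\leq\eta\Big(\frac{u(\gamma^jx)}{u(x)}\Big).
$$
Letting $k\to\infty$ shows that the right-hand side bounds the smallest singular value of $A^j$. This bound tends to $0$ as $j\to\infty$, so $\lambda<1$.

All eigenvalues of $A$ have modulus $\lambda$, so none is a product of two or more of them. By Sternberg's theorem \cite{st}, or Poincar\'e's in the analytic case, there is a local diffeomorphism $N$ at $p$ with $N\gamma=AN$. The formula $N=A^{-k}N\gamma^k$ extends it to a diffeomorphism $S^n\setminus\{q\}\to\bbR^n$, and shows that $H(DN)$ is bounded. A point is removable for quasiconformal maps, which completes the proof.
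\cqfd

From now on we identify $S^n$ with $\widehat{\bbR}^n$ by means of $N$. Thus $\gamma=\lambda O$, each $f\in G$ is smooth on $\bbR^n\setminus\{f^{-1}(\infty)\}$, and $G$ satisfies (Q1) with new constants. The original smooth structure at $\infty$ is not yet known to be the standard one. A chart for it is given by any element $f_0\in G$ with $f_0(\infty)\neq\infty$.

We fix such an $f_0$, and a sequence $k_j\to\infty$ with $O^{k_j}\to\mathrm{Id}$. We put
$$
L=\Lambda\setminus\{\infty\},\qquad E=\mbox{the linear span of }L,\qquad d(x)=\mathrm{dist}(x,L).
$$
The set $L$ is infinite and contains $0$. Both $L$ and $E$ are $\gamma$-invariant.

\subsection{The Schwarzian symbol along the limit set}
\begin{lem}
\label{conf}
There is an inner product on $\bbR^n$ for which $Df(x)$ is a similarity whenever $f\in G$, $x\in L$ and $f(x)\neq\infty$.
\end{lem}
{\bf Proof.} Write $\bar Df=Df/|\det Df|^{1/n}$ and $G^*=\{f\in G:f(0)\neq\infty\}$. The closure $P$ of $\{\bar Df(0):f\in G^*\}$ is a compact subset of $\mathrm{GL}_n(\bbR)$. If $f_1,f_2\in G^*$, then $f_1\gamma^{k_j}f_2\in G^*$ for large $j$, and
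$$
\bar D(f_1\gamma^{k_j}f_2)(0)=\bar Df_1\big(\gamma^{k_j}f_2(0)\big)\,O^{k_j}\,\bar Df_2(0)\longrightarrow\bar Df_1(0)\,\bar Df_2(0).
$$
So $P$ is a compact subsemigroup of $\mathrm{GL}_n(\bbR)$, hence a compact group. Choose a $P$-invariant inner product.

If $x=g(0)$ with $g\in G^*$, and $f(x)\neq\infty$, then $Df(x)=D(fg)(0)\,Dg(0)^{-1}$ is a similarity. The orbit of $0$ is dense in $\Lambda$, and the lemma follows by continuity.
\cqfd

We take this inner product as our Euclidean metric $\g_0$. It is preserved by $O$, since $O\in P$.

\begin{lem}
\label{flat}
{\rm (i)} One has $\dim E=m$.

{\rm (ii)} If a smooth function on an open set $V\subset E$ vanishes on $L\cap V$, then so do all its derivatives.
\end{lem}
{\bf Proof.} Since $L\subset E$, we have $m\leq\dim E$. Conversely, let $W$ be an $m$-dimensional submanifold containing a non-empty open subset of $\Lambda$. This subset meets the orbit of $0$. After moving $W$ by an element of $G$, we may assume that it contains a neighborhood of $0$ in $L$. For $x\in L$, the points $\gamma^{k_j}x$ eventually lie in $W$, and $\lambda^{-k_j}\gamma^{k_j}x\to x$. Hence $x\in T_0W$. This proves (i).

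Let $\varphi$ vanish on $L\cap V$. If its differential were non-zero at a point $x\in L\cap V$, a neighborhood of $x$ in $\Lambda$ would lie in a hypersurface of $E$. This contradicts the definition of $m$. So the first derivatives of $\varphi$ vanish on $L\cap V$, and (ii) follows by induction.
\cqfd

For $f\in G$, put $U_f=E\setminus\{f^{-1}(\infty)\}$, and define on $U_f$
$$
\nu_f=\mbox{the component of $f|_E$ in }E^\perp,\qquad
\mu_f=\mbox{the trace-free part of }(f|_E)^*\g_0 .
$$
The first measures the failure of $f$ to preserve $E$, and the second its failure to be conformal on $E$. When $m=n$, the tensor $\mu_f$ has the same zeros, with the same orders, as the symbol $\sigma(f)$ written with the metric $\g_0$.

\begin{pro}
\label{formal}
{\rm (i)} Both $\nu_f$ and $\mu_f$ vanish to infinite order on $L\cap U_f$.

{\rm (ii)} Given $f\in G$, $R>0$ and an integer $r\geq1$, there is a constant $C$ such that
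\begin{equation}
\label{est}
\mathrm{dist}(fw,E)+\log H\big(Df(w)|_E\big)\leq C\,d(fw)^r
\end{equation}
for all $w\in E$ with $|w|\leq R$ and $|fw|\leq R$.
\end{pro}
{\bf Proof.} On $L\cap U_f$, the function $\nu_f$ vanishes because $f(\Lambda)=\Lambda$, and $\mu_f$ vanishes by Lemma \ref{conf}. Lemma \ref{flat} gives (i).

The points $w$ in (ii) form a compact set $X\subset U_f$. On $X$, the left-hand side of (\ref{est}) is at most a constant times $|\nu_f|+|\mu_f|$. Choose $r_0>0$ so that the closed $r_0$-neighborhoods of $X$ and $f(X)$ miss $f^{-1}(\infty)$ and $f(\infty)$, respectively.

If $d(w)\leq r_0$, apply Taylor's formula on the segment joining $w$ to a nearest point of $L$. This segment lies in $E$, and we get the bound $Cd(w)^r$. If $d(w)>r_0$, the same bound holds by compactness.

It remains to see that $d(w)\leq C'd(fw)$ on $X$. If $d(fw)\leq r_0$, this holds because $f^{-1}$ preserves $\Lambda$ and is uniformly Lipschitz on the $r_0$-balls centered on $f(X)$. Otherwise it follows from $d(w)\leq R$.
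\cqfd

\begin{lem}
\label{end}
Suppose that $\nu_f\equiv0$ for all $f\in G$. Then $\Sigma=\widehat E$ is a closed $G$-invariant submanifold for the original smooth structure. If moreover $m\geq2$ and $\mu_f\equiv0$ for all $f\in G$, then Theorem {\rm\ref{main}(i)} holds with $h=N|_\Sigma$.
\end{lem}
{\bf Proof.} By continuity, each $f$ and its inverse map $\widehat E$ into itself. The chart $f_0$ at $\infty$ therefore carries $\Sigma$ to an open piece of $E$. So $\Sigma$ is a submanifold.

Under the second assumption, each $f$ is a homeomorphism of $\widehat E$ that is conformal off at most two points. It is a M\"obius transformation, by Liouville's theorem if $m\geq3$ and by removability of isolated singularities if $m=2$. This applies to $f_0$, so the smooth structure of $\Sigma$ at $\infty$ is the standard one of $\widehat E$.
\cqfd

\noindent{\bf Proof of Theorem \ref{main} in cases (b) and (c).} In case (b), $L=E=\bbR^n$, so $\nu_f$ and $\mu_f$ vanish identically. In case (c), they are analytic on the connected set $U_f$ and vanish to infinite order at a point, so again they vanish identically. Lemma \ref{end} applies in both cases.
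\cqfd

\subsection{One-ended groups}
We now assume (a). We must show that $\nu_f$ and $\mu_f$ vanish on $E\cap\Omega$. Note that $\Omega=\bbR^n\setminus L$. The constant in (\ref{est}) depends on $f$, so we shall use that estimate for finitely many elements only. All other elements are controlled by the next lemma.

\begin{lem}
\label{dist}
{\rm (i)} If $g\in G$, $z\in\Omega$ and $|w-z|\leq d(z)/2$, then
\begin{equation}
\label{holder}
|gw-gz|\leq d(gz)\;\eta\Big(\frac{4|w-z|}{d(z)}\Big).
\end{equation}

{\rm (ii)} For $z\in\Omega$ and $R>0$, one has $\displaystyle\sum_{g\in G,\ |gz|\leq R}d(gz)^n<\infty$.
\end{lem}
{\bf Proof.} Let $a,b\in\Lambda$ be such that $ga$ is a point of $L$ nearest to $gz$, and $gb=\infty$. Then $[gz,gb,gw,ga]=|gw-gz|/d(gz)$. We have
$$
|z-a|\geq d(z),\qquad |b-w|\geq d(z)/2,\qquad |b-a|\leq|b-w|+|w-z|+|z-a|.
$$
Hence
$$
[z,b,w,a]=\frac{|z-w|\,|b-a|}{|z-a|\,|b-w|}\leq\frac{4|w-z|}{d(z)},
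$$
and this remains true if $a$ or $b$ is $\infty$. Now (i) follows from (Q1).

Fix $\varepsilon\in(0,\frac14]$ with $\eta(4\varepsilon)\leq\frac12$. Let $B\subset\Omega$ be the closed ball of radius $d(z)/2$ about $z$. By (i) applied to $g^{-1}$, the set $g(B)$ contains the ball of radius $\varepsilon d(gz)$ about $gz$. The sets $g(B)$ have bounded overlap, by proper discontinuity. If $|gz|\leq R$, then $d(gz)\leq R$, so these balls lie in a bounded region. Comparing volumes gives (ii).
\cqfd

We keep this $\varepsilon$. Choose $R$ so large that $|f_0x|\leq R$ whenever $|x|>R$. Let ${\cal S}$ be a finite symmetric generating set of $G$, and put
$$
T=\{1,f_0\}\cdot{\cal S}\cdot\{1,f_0^{-1}\}.
$$

\begin{lem}
\label{chain}
Let $z\in\Omega$, $f\in G$ and $\theta>0$. For large $k$, there is a chain $g_0,\ldots,g_l$ in $G$ with $g_0=\gamma^k$, $g_l=\gamma^kf$ and
$$
g_ig_{i-1}^{-1}\in T,\qquad |g_iz|\leq R,\qquad \sum_{i=0}^l d(g_iz)^n\leq\theta .
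$$
\end{lem}
{\bf Proof.} Choose a finite set $F\subset G$ such that the terms of the series in Lemma \ref{dist}(ii) with $g\notin F$ add up to at most $\theta$. Consider the Cayley graph with edges $\{g,sg\}$, $s\in{\cal S}$. It has one end, and $\gamma$ has infinite order. So for large $k$ there is a path from $\gamma^k$ to $\gamma^kf$ that avoids $F\cup f_0^{-1}F$.

Replace every vertex $g$ of this path with $|gz|>R$ by $f_0g$. For large $k$ the endpoints are unchanged, since $\gamma^kz$ and $\gamma^kfz$ tend to $0$. The new chain avoids $F$ and has the first two properties. After erasing loops its vertices are distinct, which gives the third.
\cqfd

\begin{pro}
\label{key}
Under assumption {\rm (a)}, $\nu_f\equiv0$ and $\mu_f\equiv0$ for all $f\in G$.
\end{pro}
{\bf Proof.} Fix $f\in G$ and $z\in E\cap\Omega$. Take a chain as in Lemma \ref{chain}, and put $t_i=g_ig_{i-1}^{-1}$ and $d_i=d(g_iz)$. Choose $r$ with $(r-1)\alpha\geq n$. Let $C$ be a constant for which (\ref{est}) holds with exponent $r$ and radius $2R$, for all elements of $T$. No constant below depends on $\theta$ or on the chain, and $\theta$ is taken sufficiently small.

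Let us first prove that $fz\in E$. We construct points $z_0=z,z_1,\ldots,z_l$ such that
\begin{equation}
\label{ind}
g_iz_i\in E,\qquad |z_i-z_{i-1}|\leq C_1\,d(z)\,d_i^{\,n},
\end{equation}
where $C_1=2^{n+1}C_*(4C)^\alpha$. To begin with, $g_0z_0=\gamma^kz\in E$.

Suppose that $z_0,\ldots,z_{i-1}$ have been constructed. If $C_1\theta\leq\varepsilon$, then $|z_{i-1}-z|\leq\varepsilon d(z)$. Put
$$
w=g_{i-1}z_{i-1}\in E,\qquad w'=g_iz_{i-1}=t_iw .
$$
By (\ref{holder}), $|w-g_{i-1}z|\leq d_{i-1}/2$ and $|w'-g_iz|\leq d_i/2$. Therefore $|w|,|w'|\leq2R$ and
$$
0<d(w')\leq2d_i\leq2\theta^{1/n}.
$$
Let $w''$ be the orthogonal projection of $w'$ to $E$. By (\ref{est}), $|w''-w'|\leq Cd(w')^r$. For small $\theta$ we have $d(w')\leq1$ and $4Cd(w')^{r-1}\leq1$. Define $z_i=g_i^{-1}w''$. Applying (\ref{holder}) to $g_i^{-1}$ at the point $w'$, we obtain
$$
|z_i-z_{i-1}|\leq d(z_{i-1})\;\eta\big(4Cd(w')^{r-1}\big)\leq2d(z)\,C_*(4C)^\alpha\,d(w')^n\leq C_1\,d(z)\,d_i^{\,n}.
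$$
This proves (\ref{ind}).

At the end of the chain, $\gamma^kfz_l\in E$. Hence $fz_l\in E$, while $|z_l-z|\leq C_1d(z)\theta$. Letting $\theta\to0$ gives $fz\in E$. Thus $\nu_f\equiv0$ for every $f$, and $G$ preserves $\widehat E$.

Let us now prove conformality. All the points $g_iz$ lie in $E$, and the derivatives of the $t_i$ at these points preserve $E$. The function $H$ is submultiplicative and is unchanged by composition with similarities. Since $f=\gamma^{-k}t_l\cdots t_1\gamma^k$, the estimate (\ref{est}) gives
$$
\log H\big(Df(z)|_E\big)\leq\sum_{i=1}^l\log H\big(Dt_i(g_{i-1}z)|_E\big)\leq C\sum_{i=1}^l d_i^{\,r}\leq C\theta .
$$
As $\theta$ is arbitrarily small, $\mu_f(z)=0$.
\cqfd

Proposition \ref{key} and Lemma \ref{end} prove Theorem \ref{main} in case (a) when $m\geq2$. When $m=1$ they provide an invariant circle, which is treated in the Appendix.

\subsection{The osculating M\"obius transformation}
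On the circle, the Schwarzian derivative is the rate of change of the M\"obius transformation that osculates $f$. The same idea proves our second theorem.

\medskip
\noindent{\bf Proof of Theorem \ref{mainp}.} Fix $f\in G$, and let $F:U_f\to E$ be the component of $f|_E$ in $E$. Let $x\in L\cap U_f$. By Lemma \ref{conf} and Proposition \ref{formal}, $DF(x)$ is invertible and the Taylor series of $F$ at $x$ is formally conformal.

Since $m\geq3$, this series is that of a M\"obius transformation $M_x$ of $\widehat E$. This is the formal version of Liouville's theorem. Indeed, after composing with a M\"obius transformation, the $2$-jet of $F$ is the identity. The lowest non-linear term would then be a conformal Killing field homogeneous of degree at least $3$, and there is no such non-zero field.

Every M\"obius transformation $M$ with $M(x)\neq\infty$ has the form
$$
M(y)=M(x)+DM(x)\,s_b(y-x),\qquad s_b(y)=\frac{y+|y|^2b}{1+2\langle b,y\rangle+|b|^2|y|^2},
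$$
where $-2mb$ is the gradient of $\log|\det DM|$ at $x$. Apply this formula to the $2$-jet of $F$ at $x$, replacing $DF(x)$ by $|\det DF(x)|^{1/m}$ times its orthogonal polar factor. We obtain a smooth map $\Phi$ from a neighborhood of $L\cap U_f$ in $E$ to $\Mob(\widehat E)\subset\mathrm O(m+1,1)$.

At each $x\in L\cap U_f$, the map $F$ agrees with $M_x$ to infinite order. So $\Phi(x)=M_x$ and $D\Phi(x)=0$. By Sard's theorem, the values taken on $L\cap U_f$ by any matrix entry of $\Phi$ form a null set. But $L\cap U_f=\Lambda\setminus\{\infty,f^{-1}(\infty)\}$ is connected. Hence $M_x$ is a constant $\rho(f)$, and $f=\rho(f)$ on $\Lambda$ by continuity.

By the definition of $m$, the set $\Lambda$ lies in no round hypersphere of $\widehat E$. So $\rho(f)$ is determined by its restriction to $\Lambda$, and $\rho$ is a homomorphism. The required embedding is $N|_\Lambda$.
\cqfd

\section{Relation to Kleinian groups}
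\subsection{The isomorphism theorem}
In the next statement there is no assumption on the limit set or on the number of ends.

\begin{thm}
\label{iso}
Let $G\subset\Diff(S^n)$ be a finitely generated discrete quasiconformal group.

{\rm (i)} If $G$ is one-ended, then either it is virtually $\bbZ^k$ with $k\leq n$, or its quotient by a finite normal subgroup is isomorphic to a discrete subgroup of $\Mob(S^n)$.

{\rm (ii)} If $G$ is torsion-free, then it is isomorphic to a discrete subgroup of $\Mob(S^{n+1})$.

{\rm (iii)} If $G$ has Kazhdan's property {\rm (T)}, then it is finite.
\end{thm}
We first deal with parabolic groups. The rescaling in the second half of the next proof recovers a case of Martin's theorem \cite{m89}, and is included for completeness.

\begin{pro}
\label{para}
If $G$ is as in Theorem {\rm\ref{iso}} and $\Lambda$ is a single point $p$, then $G$ is virtually $\bbZ^k$ with $k\leq n$.
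\end{pro}
{\bf Proof.} Let us show that $G$ has polynomial growth. Use a stereographic coordinate with $p=\infty$. Then $G$ acts properly discontinuously on $\bbR^n$, and (Q1) becomes
\begin{equation}
\label{qs}
\frac{|fa-fc|}{|fa-fe|}\leq\eta\Big(\frac{|a-c|}{|a-e|}\Big).
\end{equation}
Let $B_r$ be the closed ball of radius $r>0$ about $0$, and suppose that $|f(0)|\leq r$. If $|fx-f(0)|>2r$ for all $x\in\partial B_r$, then $f^{-1}$ maps $B_r$ into its interior. This contradicts proper discontinuity. So $|fx-f(0)|\leq2r$ for some $x\in\partial B_r$, and (\ref{qs}) gives
\begin{equation}
\label{ball}
f(B_r)\subset B_{C_0r},\qquad C_0=1+2\eta(1).
\end{equation}

Let $R_j$ be the maximum of $1$ and of the numbers $|f(0)|$, for $f$ of word length at most $j$. By (\ref{ball}), $R_{2j}\leq C_0R_j$. So $R_j$ grows at most polynomially.

Let $f$ have length at most $j$, and put $R=R_j$. By (\ref{ball}), $f^{-1}(B_{2R})\subset B_{2C_0R}$. If $|y-f(0)|\leq R$, compare $y$ with a point at distance exactly $R$ from $f(0)$. Then (\ref{qs}) gives
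$$
|f^{-1}y|\leq2C_0R\;\eta\big(|y-f(0)|/R\big).
$$
Hence $f(B_1)$ contains the ball of radius $c_0R^{1-1/\alpha}$ about $f(0)$, for a fixed $c_0\in(0,1)$. These balls lie in $B_{2R}$ and have bounded overlap. There are therefore $O(R_j^{\,n/\alpha})$ elements of length at most $j$.

By Gromov's theorem \cite{gr}, the infinite group $G$ has a torsion-free nilpotent subgroup $G_0$ of finite index. Let $c\neq1$ be central in $G_0$.

We now use a stereographic coordinate with $p=0$. By (Q2), $c^{\pm j}\to0$ locally uniformly off $0$. Fix distinct points $z_0,z_1\neq0$, and put, for large $j$,
$$
a_j=c^jz_0,\qquad \ell_j=|c^jz_1-a_j|,\qquad \varphi_j=(c^j-a_j)/\ell_j .
$$
Then $\varphi_j(z_0)=0$, $|\varphi_j(z_1)|=1$ and $\varphi_j(c^{-j}\infty)=\infty$, with $c^{-j}\infty\to0$. So no subsequence collapses, and a subsequence converges to a homeomorphism $\varphi$ with $\varphi(0)=\infty$.

Every $f\in G_0$ commutes with $c$, so
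$$
\varphi_jf\varphi_j^{-1}(y)=\big(f(a_j+\ell_jy)-a_j\big)/\ell_j .
$$
The derivative of the right-hand side tends to $Df(0)$ locally uniformly. Hence $\varphi f\varphi^{-1}$ is affine, with linear part $Df(0)$. These linear parts form a group on which $H$ is bounded, so they are similarities for some inner product. Their ratios are $1$, by proper discontinuity. Thus $G_0$ is a discrete group of Euclidean isometries of $\bbR^n$, and Bieberbach's theorem completes the proof.
\cqfd

\noindent{\bf Proof of Theorem \ref{iso}.} A one-ended group is neither finite nor virtually cyclic. So either Proposition \ref{para} or Theorem \ref{main} applies to it. In the second case, every sequence of distinct elements has a subsequence that collapses on $\Sigma$. The homomorphism $G\to\Mob(S^m)\subset\Mob(S^n)$ therefore has finite kernel and discrete image. This proves (i).

Let us prove (ii). By the theorems of Grushko and Stallings \cite{sta}, $G$ is a free product of finitely many finitely generated groups $G_i$, each infinite cyclic or one-ended. A torsion-free group that is virtually $\bbZ^k$ is a crystallographic group in dimension $k$. Hence, by (i), each $G_i$ is isomorphic to a discrete subgroup $\Gamma_i\subset\Mob(S^n)$.

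The group $\Gamma_i$ acts freely and properly discontinuously on $S^{n+1}\setminus S^n$. Choose a closed ball $D_i\subset S^{n+1}$ that is moved off itself by every non-trivial element of $\Gamma_i$. After conjugating each $\Gamma_i$ in $\Mob(S^{n+1})$, we may assume that the complements of the $D_i$ have disjoint closures. Then every non-trivial reduced word moves the non-empty open set $\bigcap_i\mathrm{int}\,D_i$ off itself. So the $\Gamma_i$ generate a discrete group isomorphic to their free product.

For (iii), an infinite group with property (T) is not virtually abelian. It fixes a point in every tree on which it acts, so it is one-ended by Stallings' theorem. It also fixes a point in every real hyperbolic space on which it acts by isometries (see \cite{bhv}). This contradicts (i).
\cqfd

\subsection{Deformations of Kleinian groups}
Two examples show that Theorem \ref{main}(ii) fails for groups with more than one end, and also when the limit set lies in a proper submanifold.

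\begin{ex}{\rm
Let $\Gamma$ be a finitely generated non-elementary Kleinian group with more than one end and with $\Omega\neq\emptyset$. One may take a Schottky group with $m(\Gamma)=n$. There is an infinite set $X\subset\Gamma\setminus\{1\}$, with infinite complement, that differs from each translate $gX$ by a finite set. Choose a closed ball $B\subset\Omega$ with pairwise disjoint translates, and a diffeomorphism $\varphi\neq\mathrm{Id}$ supported in its interior. For $g\in\Gamma$, define
$$
\tilde g=g\,v\,\varphi^{\,\mathbf 1_X(gv)-\mathbf 1_X(v)}\,v^{-1}\ \mbox{ on }vB\quad(v\in\Gamma),\qquad \tilde g=g\ \mbox{ elsewhere.}
$$
Each $\tilde g$ differs from $g$ on finitely many balls only. So the $\tilde g$ form a discrete quasiconformal group of diffeomorphisms, with the same limit set as $\Gamma$.

Suppose that this group preserves a continuous conformal structure $\tau$. Take a stereographic coordinate in which a loxodromic element of $\Gamma$ is a linear contraction. Then $\tau$ is constant near $0$. This constant structure is preserved near $0$, hence everywhere, by an element of $\Gamma$ that moves $\infty$. Up to scale and a fixed orthogonal map, the derivatives of that element run through all reflections. Therefore $\tau$ is the round structure near $0$, and by invariance near $\Lambda$.

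For all but finitely many $v$, the ball $vB$ lies in this neighborhood of $\Lambda$. On $B$ we have $\tilde v=v\varphi$ if $v\in X$, and $\tilde v=v$ otherwise. It follows that $\varphi$ is conformal, which is absurd. So the group is not even $C^1$ conjugate to a M\"obius group.
}\end{ex}

\begin{ex}{\rm
Let $n\geq3$, and let $\Gamma$ be a cocompact lattice in $\Mob(S^{n-2})$. It acts on $S^n\subset\bbR^{n-1}\times\mathbb C$ by maps $(u,w)\mapsto(g_1(u),c_g(u)w)$, where $c_g>0$ is analytic. For real $s$, conjugate this action by the bi-Lipschitz map $(u,w)\mapsto(u,|w|^{is}w)$. We obtain the real-analytic quasiconformal action
$$
(u,w)\longmapsto\big(g_1(u),\,c_g(u)^{1+is}\,w\big).
$$
A loxodromic element with multiplier $\lambda$ now rotates the oriented normal planes of $S^{n-2}$ at its two fixed points by the angles $s\log\lambda$ and $-s\log\lambda$. If the action were smoothly conjugate to a M\"obius action, the conjugacy would send $S^{n-2}$ to a round sphere, by Lemma \ref{flat}(i). The two angles would then agree modulo $2\pi$. This fails for generic $s$.
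}\end{ex}

\begin{rmk}{\rm
We do not know whether, under assumption (a) with $m<n$, the action on the whole of $S^n$ is always \emph{quasiconformally} conjugate to a M\"obius action.
}\end{rmk}

\section{Appendix}
We complete the proof of Theorem \ref{main} under assumption (a) when $m=1$. Conformality is an empty condition on a curve, and the classical derivative (\ref{clas}) takes over.

By Proposition \ref{key} and Lemma \ref{end}, $\Sigma$ is an invariant smooth circle. The group $G$ acts on it with finite kernel. Its image $\bar G$ is a finitely generated, one-ended, discrete convergence group.

By the theorem of Tukia, Gabai and Casson--Jungreis \cite{t88,ga,cj}, the orientation-preserving subgroup of $\bar G$ is topologically conjugate to a Fuchsian group. This Fuchsian group is cocompact, since otherwise it would be virtually free. Let $G_0$ be a normal subgroup of finite index in $\bar G$ that preserves orientation and is a closed surface group. By the theorem of Ghys quoted in the Introduction, there is a diffeomorphism $\Sigma\to\mathbb{RP}^1$ that carries $G_0$ to a cocompact subgroup of $\mathrm{PSL}_2(\bbR)$. We use it as a coordinate.

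Let $f\in\bar G$ and $g\in G_0$. Then $fg=g_1f$ with $g_1\in G_0$, and the cocycle identity gives
$$
g^*S(f)=S(f).
$$
Hence $S(f)$ vanishes at every fixed point of a hyperbolic element of $G_0$. These points are dense. Thus $S(f)\equiv0$, and $f\in\mathrm{PGL}_2(\bbR)=\Mob(S^1)$.
\cqfd

\end{document}
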